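\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\parskip\smallskipamount
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\scT}{\mathscr{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\wgt}{\mathrm{Wgt}}
\newcommand{\bT}{\overline{T}}
\newcommand{\bnu}{\overline{\nu}}
\newcommand{\II}[2]{[\![#1,#2]\!]}

\begin{document}
\title[Exceptional times without exact solvability]{Dimension zero for exceptional bigeodesic times in non-integrable last passage percolation}
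\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When the environment of a planar first or last passage percolation (LPP) model is resampled in time, bi-infinite geodesics may appear on a set $\scT$ of exceptional times. Bhatia conjectured that $\scT$ has Hausdorff dimension zero. The conjecture is critical: it should fail if the fluctuation exponent is any smaller than $1/3$. It has been proved for Brownian LPP, which is exactly solvable. We prove it, with no unproved hypothesis, for an infinite-dimensional family of models with no known exact solution: LPP through weighted Poisson points with a quadratic step cost. We also rule out exceptional times in any fixed direction. The main estimate says that a given unit interval is crossed by some geodesic of length $n$, at some time in $[0,n^{-1/3}]$, with probability $n^{-1/3+o(1)}$.
\end{abstract}
\maketitle
\tableofcontents

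\section{Introduction}

First passage percolation (FPP) makes $\ZZ^2$ into a random metric space by giving its edges independent random lengths. Last passage percolation (LPP) is the directed analogue, in which paths maximise a random weight. Both are expected to lie in the Kardar--Parisi--Zhang (KPZ) class, where a geodesic of length $n$ has weight fluctuations of order $n^{1/3}$ and wanders by $n^{2/3}$.

A \emph{bigeodesic} is a bi-infinite path all of whose finite pieces are geodesics. The question of their existence goes back to Furstenberg \cite{Kes86}. For FPP it is equivalent to the existence of non-constant ground states in the planar disordered Ising ferromagnet \cite{ADH17}. Non-trivial bigeodesics were excluded for exponential LPP in \cite{BHS22,BBS20}. They were recently excluded for planar FPP with continuous weights, under a moment condition, in \cite{OAI26}.

An event of probability zero may still occur at random times once the environment evolves. The best known example is the infinite cluster in critical dynamical percolation \cite{HPS97,SS10,GPS10}. Bhatia raised the corresponding problem for bigeodesics, first for FPP and then for LPP.

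\begin{question}[{\cite[Questions 1 and 2]{Bha25a}}]\label{q:main}
Resample the weights independently at rate one, and let $\scT$ be the set of times at which a non-trivial bigeodesic exists. Is $\scT$ non-empty, and what is its Hausdorff dimension?
\end{question}

\begin{conjecture}[{\cite[Conjecture 4]{Bha25a}}]\label{conj}
In a dynamical LPP model, $\scT$ almost surely has Hausdorff dimension zero.
\end{conjecture}

For exponential LPP, \cite{Bha25a} shows that with probability at least $c/\log n$ the origin lies on a geodesic of length $n$ at some time in $[0,1]$. For Brownian LPP, \cite{Bha25b} bounds the dimension by $1/2$, and \cite{Bha26} proves Conjecture~\ref{conj}.

All three papers rely on exact solvability, and the following heuristic shows why. Suppose that weight fluctuations have order $n^\chi$. A given site should then lie on some geodesic of length $n$ with probability $n^{-\chi}$, and such geodesics should change after a time $n^{2\chi-1}$. This suggests that $\scT$ has dimension $1-\chi/(1-2\chi)$ whenever this number is positive. So the conjecture should be false for every $\chi<1/3$, and a proof has to capture the exact KPZ exponent. Question~\ref{q:main}, however, was posed for models that are not solvable.

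In this paper we prove the conjecture for a family of such models. Each line $\{k\}\times\RR$, $k\in\ZZ$, called a \emph{layer}, carries a Poisson process of points with i.i.d.\ positive weights of law $\nu$. A path chooses a position $\gamma_k$ in each layer. It earns the weight of every point on which it lands, and pays $\frac12(\gamma_k-\gamma_{k-1})^2$ for each step. Points die at rate one, and new points are born at the matching rate.

We assume throughout that $\nu$ has a density $\rho$ on $(0,\infty)$ and that, with $\bnu(m)=\nu((m,\infty))$, there is $A\ge1$ such that
\begin{equation}\label{eq:ass}
\bnu(m)\le Ae^{-m^{1/A}},\qquad \rho(m)\le A(1+m)^A\,\bnu(m)\qquad\text{for all }m>0.
\end{equation}
Examples are the exponential and half-Gaussian laws, and all Gamma and Weibull laws with shape parameter at least one. We know of no exact solution for any $\nu$, and we use none.

\subsection{Main results}
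This model has no trivial bigeodesics, so $\scT$ is the set of all times with a bigeodesic. A path $\gamma\colon\ZZ\to\RR$ is \emph{$\theta$-directed} if $\gamma_k/k\to\theta$ as $|k|\to\infty$.

\begin{theorem}\label{thm:dim}
Almost surely, $\scT$ has Hausdorff dimension zero, and indeed packing dimension zero. For each fixed $\theta\in\RR$, almost surely there is no time at which a $\theta$-directed bigeodesic exists.
\end{theorem}

Theorem~\ref{thm:dim} comes from a sharp estimate for finite geodesics. Let $\cH_n(K,t)$ be the event that, at some time in $[0,t]$, there is a geodesic $\gamma$ from layer $-n$ to layer $n$ with $\gamma_0\in[0,1)$ and $|\gamma_{\pm n}|\le Kn$.

\begin{theorem}\label{thm:hit}
For each fixed $K>0$,
\[
n^{-1/3-o(1)}\le\PP\big(\cH_n(K,0)\big)\le\PP\big(\cH_n(K,n^{-1/3})\big)\le n^{-1/3+o(1)}.
\]
\end{theorem}

The upper bound is the estimate that \cite[Section 4.4]{Bha25a} singles out as sufficient for the conjecture. Since the KPZ estimates that it needs cannot be quoted for this model, we prove them as well.

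We do not decide whether $\scT$ is empty. Our proof also does not cover lattice or undirected models; see Section~\ref{sec:open}.

\paragraph{\textbf{Notational comments}} We write $\II jk=[j,k]\cap\ZZ$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-C})$ for every $C$, uniformly in the parameters. We write $X\preceq Y$ if, for every $\eta>0$, w.o.p.\ $X\le n^\eta Y$. Layers and positions are \emph{in range} if they are at most $n^D$ in absolute value, where $D$ is arbitrary but fixed. Probability measures are completed, so that events defined by the existence of a path are measurable.

\section{Model definitions and background}

\subsection{Dynamical Poisson last passage percolation}
Take a Poisson process of quintuples $(k,x,m,b,l)$ with $k\in\ZZ$ and intensity $dx\,\nu(dm)\,db\,e^{-l}dl$ on $\RR\times(0,\infty)\times\RR\times(0,\infty)$. The environment at time $t$ is
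\[
\omega^t=\{(k,x,m):b\le t<b+l\}.
\]
This process is stationary, and $\omega^t$ is Poisson with intensity $dx\,\nu(dm)$ in each layer. Set $\xi^t_k(x)=m$ if $(k,x,m)\in\omega^t$, and $\xi^t_k(x)=0$ if there is no such point. A path $\gamma\colon\II jk\to\RR$ has weight
\[
\wgt^t(\gamma)=\sum_{j<i<k}\xi^t_i(\gamma_i)-\frac12\sum_{j<i\le k}(\gamma_i-\gamma_{i-1})^2 .
\]
For $p=(j,x)$ and $q=(k,y)$ with $j<k$, the passage time $T^t(p,q)$ is the largest weight of a path from $p$ to $q$. Any maximiser is a \emph{geodesic}. We omit $t$ when $t=0$, and put
\[
\bT(p,q)=T(p,q)+\frac{(y-x)^2}{2(k-j)},\qquad a(L)=\EE\,T((0,0),(L,0)).
\]
For $z=(i,u)$ with $j<i<k$ we have
\begin{equation}\label{eq:concat}
T(p,q)\ge T(p,z)+\xi_i(u)+T(z,q),
\end{equation}
with equality exactly when $z$ lies on a geodesic. In particular $a$ is superadditive.

\subsection{Earlier work and the origin of the ideas}
The static model is the variational problem for a Burgers equation with random kicks \cite{Bak16}, with Poisson forcing as in \cite{BCK14}. A close relative is the directed FPP model of \cite{CFNY15}. The time scale $n^{-1/3}$ for the onset of chaos was identified for Brownian LPP in \cite{GH24}.

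From \cite{Bha26} we take the overall strategy: show that passage times are stable, cover the evolving geodesics by static near-optimal paths, and refine the cover scale by scale. The Brownian comparison and volume estimates used there are unavailable here. We replace them by Lemmas~\ref{lem:hubs} and~\ref{lem:tie}, and by a different recursion. The proof of Lemma~\ref{lem:hubs} adapts the disjoint geodesic argument of \cite{BHS22}, and Lemma~\ref{lem:tie} is a form of the familiar statistical tilt symmetry.

Our fluctuation estimates come from integrating a spatial derivative of the passage time by parts. Gu and Quastel \cite{GQ24} used a Gaussian identity of this kind, together with a cancellation for two polymers in one environment, to show that white noise is invariant for the stochastic Burgers equation. Lemma~\ref{lem:fork} is a Poisson, zero-temperature counterpart of their identity. It has the form of a classical Kubo--Martin--Schwinger condition \cite{AS23}.

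\subsection{Three results from the literature}\label{sec:tools}
Let $\omega$ be a Poisson process with intensity $\lambda$.

\emph{Mecke's formula} \cite[Theorem 4.1]{LP18}. For $f$ non-negative or integrable,
\[
\EE\sum_{z\in\omega}f(z,\omega)=\int\EE f(z,\omega\cup\{z\})\,\lambda(dz).
\]

\emph{The BK inequality} \cite{vdB96}. Let $\cE_1,\dots,\cE_k$ be increasing events for a marked Poisson process in a bounded region. The probability that $\omega$ contains pairwise disjoint subsets $\omega_i\in\cE_i$ is at most $\prod_i\PP(\cE_i)$.

\emph{The moment Efron--Stein inequality} \cite[Theorems 2 and 4]{BBLM05}. Let $Z$ be a function of independent variables $X=(X_1,\dots,X_L)$, and let $Z_i'$ be its value after resampling $X_i$. Put $V=\sum_i\EE[(Z-Z_i')_+^2\mid X]$. Then, for $q\ge2$,
\begin{equation}\label{eq:BBLM}
\|Z-\EE Z\|_q\le C_q\Big(\|V\|_{q/2}^{1/2}+\big\|\max_i(Z-Z_i')_+\big\|_q\Big).
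\end{equation}

\section{Last passage percolation preliminaries}

\subsection{Elementary facts}\mbox{}

\noindent\textbf{(F1) Shears.} Translating each layer $k$ by a deterministic amount $u_k$ preserves the law of the dynamical environment. If $u_k$ is affine in $k$, this map sends geodesics to geodesics and preserves $\bT$. The law is also invariant under shifts of $k$ and reflections of $k$ or $x$.

\noindent\textbf{(F2) Kinks.} The \emph{kink} of $\gamma$ at layer $i$ is $\kappa_i(\gamma)=\gamma_{i+1}-2\gamma_i+\gamma_{i-1}$. Moving $\gamma_i$ to the midpoint of its neighbours saves a cost $\kappa_i^2/4$. Hence $|\kappa_i|\le2\sqrt{\xi_i(\gamma_i)}$ along a geodesic. In particular, a geodesic is straight between Poisson points.

\noindent\textbf{(F3) Uniqueness and ordering.} A geodesic is determined by its endpoints and the Poisson points that it visits. Since $\nu$ has a density, the geodesic between fixed endpoints is a.s.\ unique.

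If $(\gamma_i-\gamma_i')(\gamma_{i+1}-\gamma_{i+1}')\le0$, then exchanging the parts of $\gamma$ and $\gamma'$ after layer $i$ does not decrease their total weight. This has two consequences.
\begin{itemize}
\item For $y<y'$, the function $x\mapsto T((j,x),(k,y'))-T((j,x),(k,y))$ is non-decreasing.
\item Suppose that $\gamma,\gamma'$ span the same layers, that each is the unique geodesic between its endpoints, and that $\gamma_i<\gamma_i'$. Then $\gamma<\gamma'$ on all layers up to $i$, or on all layers from $i$ on. Otherwise we could exchange the maximal stretch around $i$ on which $\gamma<\gamma'$.
\end{itemize}

\noindent\textbf{(F4) A priori bounds.} Let $M(R)$ be the largest weight of a point with $|k|,|x|\le R$ that is alive at some time in $[0,1]$. Then $\PP(M(R)>u)\le CR^2\bnu(u)$. So a.s.\ $M(R)\le(\log R)^{2A}$ for all large $R$.

A path of $L$ steps that deviates by $R$ from the straight path pays an extra cost of at least $2R^2/L$. If its endpoints are in range and it is at least as heavy as the straight path, then $2R^2\le L^2M(R+n^D)$. It follows that geodesics exist. W.o.p., all geodesics with endpoints in range, at all times in $[0,1]$, lie in a box of polynomial size. Passage times and their Lipschitz constants in the endpoints have all moments bounded by powers of $n$. The largest weight $m_*$ in the smallest box containing these geodesics satisfies $\|m_*\|_q\le C_q(\log n)^{2A}$ for all $q$. In particular $m_*\preceq1$.

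\noindent\textbf{(F5) Discretisation.} Round positions and times to a grid of mesh $n^{-D'}$, with $D'$ large. The number of births and deaths in the box of (F4) during any one time step is $\preceq1$, and each changes passage times by $\preceq1$. So rounding changes every passage time by $\preceq1$. Thus a w.o.p.\ estimate on passage times for fixed endpoints and times holds, up to an error $\preceq1$, simultaneously for all endpoints in range and all times in $[0,1]$.

\subsection{Fluctuation estimates}
Put $Z_{L,y}=\bT((0,0),(L,y))-\bT((0,0),(L,0))$. It has mean zero by (F1). The next two propositions are proved in Section~\ref{sec:fluct}.

\begin{proposition}\label{prop:upper}
For all integers $q\ge1$ and $L\ge2$ and all $y\in\RR$, we have $\|Z_{L,y}\|_{2q}\le C_q|y|^{1/2}(\log L)^{2A}$.
\end{proposition}

\begin{proposition}\label{prop:lower}
As $L\to\infty$, we have $a(2L)-2a(L)\ge L^{1/3-o(1)}$.
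\end{proposition}

The following lemma uses only Proposition~\ref{prop:upper}.

\begin{lemma}\label{lem:reg}
The following hold simultaneously for all endpoints in range and all times in $[0,1]$.
\begin{enumerate}
\item[(R1)] Moving an endpoint by $u$ within its layer changes $\bT(p,q)$ by $\preceq1+|u|^{1/2}$.
\item[(R2)] If a geodesic $\gamma$ on $\II jk$ has mean slope $\theta=(\gamma_k-\gamma_j)/(k-j)$, then
\[
|\gamma_{i'}-\gamma_i-\theta(i'-i)|\preceq(i'-i)^{2/3}\qquad\text{for }j\le i<i'\le k.
\]
\item[(R3)] If $p$ and $q$ are $L$ layers apart, then $|\bT(p,q)-a(L)|\preceq L^{1/3}$.
\item[(R4)] For each $\eta>0$, w.o.p.\ every geodesic of at least $n^\eta$ steps visits a Poisson point in an interior layer.
\end{enumerate}
\end{lemma}

\begin{proof}
(R1) follows from Proposition~\ref{prop:upper}, (F1) and (F5).

For (R2), let $u$ be the deviation of $\gamma_i$ from the chord, and let $\lambda=(i-j)(k-i)/(k-j)$. Apply \eqref{eq:concat} at $\gamma_i$ and at the point of the chord in layer $i$. By (R1), $u^2/(2\lambda)\preceq1+|u|^{1/2}$, so $|u|\preceq\lambda^{2/3}$. The mean slope of $\gamma$ on $\II ik$ therefore differs from $\theta$ by $\preceq(k-i)^{-1/3}\le(i'-i)^{-1/3}$. Applying the chord bound to this piece of $\gamma$ at layer $i'$ gives (R2).

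For (R3), take $p=(0,0)$, $q=(L,0)$ and $W=n^\eta L^{2/3}$. Let $X$ be the passage time restricted to paths in $[-W,W]$, and let $X'$ be its translate by $3W$. These variables are i.i.d. By (R2), w.o.p.\ they equal the unrestricted passage times, so $|X-X'|\preceq W^{1/2}$ by (R1). Hence $X$ differs from its median by $\preceq W^{1/2}$. By (F4) the same bound holds for $|T(p,q)-a(L)|$. Now use (F1) and (F5), noting that $\eta$ is arbitrary.

Finally, $a(2)>0$, so $a(L)\ge cL$ for $L\ge2$. By (R3), w.o.p.\ $\bT>0$ whenever $L\ge n^\eta$. This gives (R4).
\end{proof}

\subsection{Stability of passage times}

\begin{lemma}\label{lem:stab}
Let $t\in[0,1]$. Simultaneously for all $s\le t$ and all $p,q$ in range that are $L$ layers apart,
\[
|T^s(p,q)-T^0(p,q)|\preceq1+\sqrt{tL}.
\]
\end{lemma}

\begin{proof}
By (F5) we may fix $s,p,q$. Given $\omega^0\cap\omega^s$, the configurations $\omega^0\setminus\omega^s$ and $\omega^s\setminus\omega^0$ are i.i.d.\ Poisson processes. So $T^0$ and $T^s$ are conditionally i.i.d.

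Apply \eqref{eq:BBLM} conditionally, with $Z=T^0(p,q)$ and $X_i$ the part of $\omega^0\setminus\omega^s$ in layer $i$. Resampling $X_i$ lowers $Z$ by at most $m_*$, and only if the geodesic uses a point of $X_i$. Given $\omega^0$, each of its points is absent from $\omega^s$ independently with probability at most $s$. Hence $V\le m_*^2\,Y$, where $Y$ is dominated by a binomial variable with parameters $L$ and $s$. Thus every moment norm of $T^s-T^0$ is at most a constant times $(\log n)^{2A}(1+\sqrt{sL})$.
\end{proof}

\section{Outline of the proof}

\subsection{From evolving geodesics to static near-geodesics}
Consider a time interval slightly shorter than $n^{-1/3}$. By Lemma~\ref{lem:stab}, passage times over $L\le n$ layers change during this interval by much less than $L^{1/3}$. So every geodesic seen in this interval is nearly optimal at time $0$, at every large scale.

We show that such paths cover only $n^{1+o(1)}$ unit cells in a tube of length $n$ and width $n^{2/3}$. By translation invariance, a given cell is then covered with probability at most $n^{-2/3+o(1)}$. Summing over $n^{1/3}$ directions gives the upper bound in Theorem~\ref{thm:hit}.

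\subsection{Hubs and near ties}
The endpoints of a piece of an evolving geodesic are random, so estimates are needed for all endpoints at once. Near ties for \emph{some} endpoints are unavoidable.

We first show that the geodesics crossing a box of size $L\times L^{2/3}$ can all be routed through $n^{o(1)}$ points, which we call hubs. Only near ties between hubs matter. These are polynomially unlikely, by an exact consequence of shear invariance. They are also local events, so few of the strips inside a larger box contain one. This gives a recursion that loses only a factor $n^{o(1)}$ from one scale to the next.

\subsection{Where the exponent $1/3$ comes from}
The derivative of a passage time in its endpoint can be written as a sum of kinks, and each kink is the derivative in the position of one Poisson point. We integrate by parts in the position and the weight of that point.

For two geodesics with a common source, the resulting terms cancel where the geodesics agree and vanish where they are apart. Only the point where they separate contributes, and its contribution is positive and of order $n^{o(1)}$. Hence the variance of $Z_{L,y}$ grows linearly in $y$. Balancing $\sqrt y$ against $y^2/L$ gives $y=L^{2/3}$.

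\section{Open questions}\label{sec:open}

\begin{question}
Is $\scT$ empty in this model?
\end{question}

Our estimates lose factors $n^{o(1)}$, which is too much to decide this.

\begin{question}
Does Theorem~\ref{thm:dim} hold for lattice LPP with general weights, or for undirected FPP?
\end{question}

We use translations and shears, which the lattice lacks in continuous form. In an undirected model, geodesics may separate while heading backwards, and then the sign in Lemma~\ref{lem:fork} is lost.

\begin{question}
Do exceptional times exist in dimension $d\ge3$?
\end{question}

In dimension $d$, the heuristic of the introduction replaces the probability $n^{-\chi}$ by $n^{-(d-1)\chi}$. It therefore predicts exceptional times whenever $\chi<1/(d+1)$.

\section{Proof of Theorems \ref{thm:dim} and \ref{thm:hit}}

In this section we assume Propositions~\ref{prop:upper} and~\ref{prop:lower}.

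\subsection{Hubs}
Let $I$ be an interval. The \emph{hub set} $H$ of the strip $\II{-L}{L}$ with window $I$ is the set of values $\gamma_0$, as $\gamma$ ranges over the geodesics on $\II{-L}{L}$ with rational endpoints in $I$. It depends only on the layers strictly between $-L$ and $L$.

\begin{lemma}\label{lem:hubs}
Fix $c>0$ and $0<\varepsilon<c/10$. Let $L\in[n^c,n]$ be a power of $2$, and let $I$ have length at most $n^\varepsilon L^{2/3}$. Then w.o.p.\ $|H|\le n^{15\varepsilon}$, and any two points $(-L,x)$ and $(L,y)$ with $x,y\in I$ are joined by a geodesic with $\gamma_0\in H$.
\end{lemma}

\begin{proof}
The second claim follows from the first, by \eqref{eq:concat} and the continuity of $T$ in the endpoints.

Let $k=\lceil n^{7\varepsilon}\rceil$. Suppose that there are more than $k^2$ geodesics with rational endpoints in $I$ and distinct values of $\gamma_0$. Order them partially, by declaring $\gamma\prec\gamma'$ if $\gamma<\gamma'$ on $\II{-L}{0}$. There is a chain or an antichain of size $k$. By (F3), the members of an antichain are strictly ordered on $\II0L$.

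Let $I'$ be the interval of length $2n^\varepsilon L^{2/3}$ concentric with $I$. By symmetry, (R2) and (R3), it suffices to show that w.o.p.\ there are no $k$ strictly ordered paths $\gamma\colon\II0L\to I'$, each satisfying
\begin{equation}\label{eq:heavy}
\wgt(\gamma)+\frac{(\gamma_L-\gamma_0)^2}{2L}\ge a(L)-n^{\varepsilon/10}L^{1/3}.
\end{equation}

Let $J\in[n^{2\varepsilon},2n^{2\varepsilon})$ be a power of $2$, and put $\ell=L/J$ and $b=n^{-\varepsilon}\ell^{2/3}\ge1$. Cover $I'$ by at most $n^{4\varepsilon}$ disjoint intervals of length $b$. For a sequence $\mathbf I=(I_0,\dots,I_J)$ of these intervals, let $\cE(\mathbf I)$ be the event that some path in $I'$ satisfies \eqref{eq:heavy} and has $\gamma_{j\ell}\in I_j$ for all $j$. This event is increasing. We claim that
\begin{equation}\label{eq:half}
\PP(\cE(\mathbf I))\le1/2.
\end{equation}

Let $x_j$ be the centre of $I_j$. By convexity of the square and (R1), w.o.p.\ the left side of \eqref{eq:heavy} for any such path is at most
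\[
\sum_{j=0}^{J-1}\bT\big((j\ell,x_j),((j+1)\ell,x_{j+1})\big)+Jn^{\varepsilon/10}\sqrt b .
\]
The summands are independent and have mean $a(\ell)$. By (R3), (F4) and Chebyshev's inequality, the sum is at most $Ja(\ell)+n^{\varepsilon/10}\sqrt J\,\ell^{1/3}$ with probability at least $3/4$. On the other hand, Proposition~\ref{prop:lower} gives
\[
a(L)\ge\tfrac J2\,a(2\ell)\ge Ja(\ell)+n^{-\varepsilon/10}J\ell^{1/3}.
\]
The three error terms add up to $n^{\varepsilon/10}\big(n^{-\varepsilon/2}+J^{-1/2}+J^{-2/3}\big)J\ell^{1/3}$. This is smaller than $n^{-\varepsilon/10}J\ell^{1/3}$, which proves \eqref{eq:half}.

Strictly ordered paths use disjoint sets of points. In each layer $j\ell$, the intervals that they visit form a non-decreasing $k$-tuple, and there are at most $(k+1)^{n^{4\varepsilon}}$ such tuples. By the BK inequality, the probability that $k$ such paths exist is at most $(k+1)^{n^{4\varepsilon}(J+1)}2^{-k}$. This decays faster than any power of $n$.
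\end{proof}

\subsection{Near ties}
Fix layers $j<i<k$, a bounded interval $I$, and bounded continuous functions $F,G$ on $I$. For $(x,z,y)\in I\times\RR\times I$, put
\begin{align*}
S(x,z,y)&=F(x)+T((j,x),(i,z))+T((i,z),(k,y))+G(y),\\
D(x,z,y)&=z-\frac{(k-i)x+(i-j)y}{k-j}.
\end{align*}
A \emph{$(\tau,d)$-tie} is a pair of triples, both with $S\ge\sup S-\tau$, whose values of $D$ differ by at least $d$.

\begin{lemma}\label{lem:tie}
For deterministic $F$ and $G$, a $(\tau,d)$-tie exists with probability at most $2(k-j)\tau/d^2$.
\end{lemma}

\begin{proof}
Let $\lambda=(i-j)(k-i)/(k-j)\le(k-j)/4$. Then
\[
S=F(x)+G(y)-\frac{(y-x)^2}{2(k-j)}-\frac{D^2}{2\lambda}+\bT((j,x),(i,z))+\bT((i,z),(k,y)).
\]
By (F1), applied separately on $\II ji$ and on $\II ik$, the field formed by the last two terms is stationary in $z$. Put $S^*(\theta)=\sup(S+\theta D)$. Completing the square shows that $S^*(\theta)$ has the law of $S^*(0)+\lambda\theta^2/2$.

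Hence $Y=S^*(\theta)+S^*(-\theta)-2S^*(0)$ has mean $\lambda\theta^2$, and it is non-negative by convexity. Take $\theta=4\tau/d$. A tie forces $Y\ge\theta d-2\tau=2\tau$, and Markov's inequality finishes the proof.
\end{proof}

\subsection{The region covered by near-geodesics}
Fix $\beta\in(0,1/10)$ and an integer $N\ge20/\beta$, and put $\eta=\beta/(250N)$. In this subsection $n=r^N$, where $r$ is a large power of $2$. Inside $T$ we abbreviate $(i,\gamma_i)$ to $\gamma_i$. Call a path $\gamma$ on $\II{-n}{2n}$ \emph{admissible} if
\begin{enumerate}
\item[(A1)] $|\gamma_0|\le n^{2/3+\eta}$, and $|\gamma_{i'}-\gamma_i|\le n^\eta|i'-i|^{2/3}$ for all $i,i'$;
\item[(A2)] whenever $j<i<k$ and $k-j\ge n^{6\beta}$,
\[
T(\gamma_j,\gamma_k)-T(\gamma_j,\gamma_i)-T(\gamma_i,\gamma_k)\le n^{-\beta}(k-j)^{1/3}.
\]
\end{enumerate}
This notion involves only the environment at time $0$. A \emph{unit cell} is a set $\{k\}\times[x,x+1)$ with $k,x\in\ZZ$.

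\begin{proposition}\label{prop:cover}
W.o.p., the admissible paths together visit at most $n^{1+5\beta}$ unit cells in the layers $0\le k<n$.
\end{proposition}

\begin{proof}
For $0\le j\le N$, a \emph{$j$-cell} is a set
\[
\{ur^j\}\times[vr^{2j/3},(v+1)r^{2j/3}),\qquad u,v\in\ZZ,\quad 0\le ur^j<n.
\]
Let $N_j$ be the number of $j$-cells visited by admissible paths. Fix $j\le N-2$ with $L=r^j\ge n^{6\beta}$. We will bound $N_{j-1}$ in terms of $N_j$ and $N_{j+2}$. Put
\[
Q=n^{30\eta},\qquad\tau=3n^{-\beta}L^{1/3},\qquad d=(L/r)^{2/3}.
\]
Only polynomially many cells can be visited, so the w.o.p.\ statements below hold for all of them at once.

\emph{Step 1: bad cells.} Consider a $j$-cell, and relabel the layers so that it lies in layer $0$. Let $I_h$ be the interval of length $2hn^\eta L^{2/3}$ with the same centre as the cell. For $u\in\{-2,-1,2,3\}$, let $H_u$ be the hub set of the strip $\II{(u-1)L}{(u+1)L}$ with window $I_5$. By Lemma~\ref{lem:hubs} with $\varepsilon=2\eta$, w.o.p.\ $|H_u|\le Q$.

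Let $p\in H_{-2}$ and $p'\in H_3$, and let $i\in[0,L)$ be a multiple of $L/r$. Define $S$ and $D$ using the layers $-L<i<2L$, the interval $I_5$, and the functions
\[
F(x)=T((-2L,p),(-L,x)),\qquad G(y)=T((2L,y),(3L,p')).
\]
Call the cell \emph{bad} if $|H_{-2}|,|H_3|\le Q$ and there is a $(\tau,d)$-tie for some choice of $(p,p',i)$.

The sets $H_{-2},H_3$ and the functions $F,G$ are independent of the layers strictly between $-L$ and $2L$. By Lemma~\ref{lem:tie},
\begin{equation}\label{eq:bad}
\PP(\text{the cell is bad})\le Q^2r\,\frac{6L\tau}{d^2}=18\,Q^2n^{-\beta}r^{7/3}\le r^{-10}.
\end{equation}
Here we used $Q^2\le r$ and $n^{-\beta}\le r^{-20}$. Badness depends only on the layers strictly between $-3L$ and $4L$.

\emph{Step 2: cells that are not bad.} Let $\gamma$ be an admissible path through the cell. Let $i$ be as above and put $z=\gamma_i$. By (A1), $\gamma$ stays in $I_4$ on $\II{-3L}{4L}$. By (R2), w.o.p.\ all geodesics between points of $I_4$ in these layers stay in $I_5$.

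Take a geodesic from $\gamma_{-3L}$ to $\gamma_i$. Reroute it by Lemma~\ref{lem:hubs}, first on $\II{-3L}{-L}$ and then on $\II{-2L}{0}$. We obtain a geodesic through some $p\in H_{-2}$ and some $x\in H_{-1}$. In the same way, there is a geodesic from $\gamma_i$ to $\gamma_{4L}$ through some $y\in H_2$ and some $p'\in H_3$.

Write $T_0=T(\gamma_{-3L},(-2L,p))+T((3L,p'),\gamma_{4L})$. By \eqref{eq:concat},
\begin{align*}
T(\gamma_{-3L},\gamma_i)+T(\gamma_i,\gamma_{4L})&\le T_0+S(x,z,y)+4m_*,\\
T(\gamma_{-3L},\gamma_{4L})&\ge T_0+\sup S.
\end{align*}
Since $m_*\preceq1$ and $n^{-\beta}L^{1/3}\ge n^\beta$, condition (A2) gives $S(x,z,y)\ge\sup S-\tau$.

Suppose that the cell is not bad. For given $i$ and $(p,x,y,p')$, the possible values of $z$ then lie within distance $d$ of each other. So the admissible paths through the cell visit at most $2Q^4r$ of the $(j-1)$-cells in the layers $[0,L)$.

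\emph{Step 3: bad cells are rare.} Consider a $(j+2)$-cell. During the $r^2L$ layers starting from it, the admissible paths through it stay in a deterministic interval $I^*$ of length $3n^\eta r^{4/3}L^{2/3}$. Of these layers, $r^2$ are multiples of $L$. Call such a layer bad if it contains a bad $j$-cell that meets $I^*$.

By \eqref{eq:bad}, each layer is bad with probability at most $r^{-8}$. These events are independent for layers spaced at least $7L$ apart. Hence there are more than $7n^\eta$ bad layers with probability at most $7r^{-6n^\eta}$. In the $L$ layers starting from a bad layer, at most $4n^\eta r^3$ of the $(j-1)$-cells meet $I^*$.

\emph{Step 4: the recursion.} Steps 2 and 3 give, w.o.p.,
\[
N_{j-1}\le2Q^4r\,N_j+28n^{2\eta}r^3N_{j+2}.
\]
In terms of $\sigma_j=N_j/r^{N-j}$, this implies
\[
\sigma_{j-1}\le n^{121\eta}\max(\sigma_j,\sigma_{j+2}).
\]
For $j\ge N-2$, (A1) alone gives $\sigma_j\le r^2$. Let $j_0$ be the largest index with $r^{j_0}<n^{6\beta}$. Iterating, we get $\sigma_{j_0}\le n^{121N\eta}r^2$.

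By (A1), the admissible paths through one $j_0$-cell visit at most $4n^\eta r^{5j_0/3}$ unit cells in the $r^{j_0}$ layers starting from it. The total number of visited unit cells is therefore at most
\[
4n^{1+\eta}\,r^{2j_0/3}\sigma_{j_0}\le4n^{1+4\beta+122N\eta+2/N}\le n^{1+5\beta}.\qedhere
\]
\end{proof}

\subsection{Completion of the proofs}
For integers $k,x$, let $\cE_n(k,x;t)$ be the event that, at some time in $[0,t]$, there is a geodesic $\gamma$ on $\II{k-n}{k+n}$ with
\[
\gamma_k\in[x,x+1),\qquad|\gamma_{k+n}-\gamma_{k-n}|\le n^{2/3},\qquad|\gamma_{k\pm n}-x|\le n^2.
\]
Its probability does not depend on $(k,x)$.

\begin{lemma}\label{lem:onedir}
We have $\PP\big(\cE_n(0,0;n^{-1/3})\big)\le n^{-2/3+o(1)}$.
\end{lemma}

\begin{proof}
Fix $\beta$ and $N$ as above, and let $t=n^{-1/3-4\beta}$. Let $n_0$ be the largest number of the form $r^N$, with $r$ a power of $2$, that is at most $n/2$. Then $n_0$ is comparable to $n$.

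Suppose that $\cE_n(k,x;t)$ occurs, with $0\le k<n_0$ and $0\le x<n_0^{2/3}$. Let $\gamma$ be a witnessing geodesic and $s$ the corresponding time. Then $\gamma$ is defined on $\II{-n_0}{2n_0}$. We check that w.o.p.\ every such $\gamma$ is admissible, with $n_0$ in place of $n$.

Condition (A1) follows from (R2). At time $s$, equality holds in \eqref{eq:concat} along $\gamma$. By Lemma~\ref{lem:stab}, the left side of (A2) for a span of $L$ layers is therefore $\preceq1+\sqrt{tL}$. For $n_0^{6\beta}\le L\le2n$ this is $\preceq n^{-2\beta}L^{1/3}$, so (A2) holds.

By Proposition~\ref{prop:cover}, w.o.p.\ at most $n_0^{1+5\beta}$ of these events occur, and there are at least $n_0^{5/3}$ of them. Taking expectations gives $\PP(\cE_n(0,0;t))\le Cn^{-2/3+5\beta}$. Finally, cover $[0,n^{-1/3}]$ by $\lceil n^{4\beta}\rceil$ intervals of length $t$, and let $\beta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hit}]
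\emph{Upper bound.} The geodesic in $\cH_n(K,n^{-1/3})$ has mean slope in $[-K,K]$. So this event is covered by $O(n^{1/3})$ images of $\cE_n(0,0;n^{-1/3})$ under shears that fix layer $0$. Now apply (F1) and Lemma~\ref{lem:onedir}.

\emph{Lower bound.} Fix a small $\varepsilon>0$ and put $w=n^{2/3+\varepsilon}$. For integers $u,v$ with $|uw|,|vw|\le Kn/2$, consider the geodesic from $(-2n,uw)$ to $(2n,vw)$. It visits $n$ unit cells in the layers $0\le k<n$. By (R2), w.o.p.\ the translate of $\cH_n(K,0)$ to each of these cells occurs, and all these cells lie in a fixed set of at most $3Kn^2$ cells.

Compare the geodesics labelled $(u,v)$ and $(u',v')$. If $(u-u')(v-v')>0$, then by (R2) w.o.p.\ they share no cell. Otherwise their mean slopes differ by $\vartheta=\ell w/(4n)$, where $\ell=|u-u'|+|v-v'|$. If they share cells in two layers $i<i'$, then (R2) gives $\vartheta(i'-i)\preceq(i'-i)^{2/3}$. So they share $\preceq\vartheta^{-3}$ cells.

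Each geodesic has $O(\ell)$ such partners for each $\ell$. The number of its cells that are shared is therefore $\preceq\sum_\ell\ell\,(n/(\ell w))^3\le Cn^{1-3\varepsilon}$. Thus w.o.p.\ these geodesics visit at least $cn(n/w)^2=cn^{5/3-2\varepsilon}$ cells in total. Hence $\PP(\cH_n(K,0))\ge c'n^{-1/3-2\varepsilon}$.
\end{proof}

To pass to bigeodesics, we need to control their directions at all times.

\begin{lemma}\label{lem:dir}
Fix $\varepsilon\in(0,1/3)$. Almost surely, every bigeodesic $\gamma$ at every time in $[0,1]$ has a slope $\theta\in\RR$ such that $|\gamma_{\pm n}\mp\theta n|=O(n^{2/3+\varepsilon})$ as $n\to\infty$ along powers of $2$.
\end{lemma}

\begin{proof}
Let $R_n=\max_{|i|\le n}|\gamma_i|$. By (F2),
\[
R_n\le|\gamma_0|+n|\gamma_1-\gamma_0|+2n^2\sqrt{M(n+R_n)}.
\]
By (F4), this forces $R_n\le n^3$ for all large $n$. So the restriction of $\gamma$ to $\II{-2n}{2n}$ is eventually in range.

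Put $\theta_n^\pm=\pm(\gamma_{\pm n}-\gamma_0)/n$. By (R2) and the Borel--Cantelli lemma, for all large dyadic $n$ the four numbers $\theta_n^\pm,\theta_{2n}^\pm$ lie within $n^{-1/3+\varepsilon}$ of the mean slope of $\gamma$ on $\II{-2n}{2n}$. Summing over dyadic scales proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
By stationarity it suffices to consider times in $[0,1]$. For $x\in\ZZ$ and an integer $K\ge1$, let $\scT_{x,K}$ be the set of such times with a bigeodesic satisfying $\gamma_0\in[x,x+1)$ and $|\gamma_{\pm n}-x|\le Kn$ for all dyadic $n$. By Lemma~\ref{lem:dir}, these countably many sets cover $\scT\cap[0,1]$.

Cover $[0,1]$ by $\lceil n^{1/3}\rceil$ intervals of length $n^{-1/3}$. By Theorem~\ref{thm:hit}, the expected number of them that meet $\scT_{x,K}$ is at most $n^{o(1)}$. By Markov's inequality and Borel--Cantelli, for each $\varepsilon>0$ this number is a.s.\ at most $n^\varepsilon$ for all large dyadic $n$. So $\scT_{x,K}$ has upper Minkowski dimension zero. This proves the first claim.

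For the second claim, (F1) lets us take $\theta=0$ and $\gamma_0\in[0,1)$. By Lemma~\ref{lem:dir}, a $0$-directed bigeodesic has $|\gamma_{\pm n}|\le n^{2/3+2\varepsilon}$ for all large dyadic $n$. For a given $n$, the event that such a geodesic exists at some time in $[0,1]$ is covered by $O(n^{1/3+2\varepsilon})$ sheared and time-shifted copies of $\cE_n(0,0;n^{-1/3})$. By Lemma~\ref{lem:onedir}, its probability tends to zero when $\varepsilon<1/6$.
\end{proof}

\section{Proof of the fluctuation estimates}\label{sec:fluct}

\subsection{Integration by parts at the fork}
Fix $L\ge2$. We use two boundary conditions:
\[
\text{(a)}\quad h(y)=T((0,0),(L,y)),\qquad\qquad
\text{(b)}\quad h(y)=\max_x\big[B(x)+T((0,x),(L,y))\big].
\]
In (b), $B$ is a smooth, periodic, stationary Gaussian function, independent of $\omega$. It is specified in Section~\ref{sec:low}.

Let $\Gamma^y$ be the maximising path. It is a.s.\ unique for fixed $y$. In case (b) this follows as in (F3), because $x\mapsto B(x)-(x'-x)^2/(2k)$ has a unique maximiser for almost every $x'$, and hence a.s.\ for fixed $x'$. The function $h$ is locally Lipschitz, and
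\[
h'(y)=-(\Gamma^y_L-\Gamma^y_{L-1})\qquad\text{for a.e.\ }y.
\]
In case (b), optimality of the starting point gives $\Gamma^y_1-\Gamma^y_0=-B'(\Gamma^y_0)$.

Fix $y>0$. By the exchange argument in (F3), the paths $\Gamma^0$ and $\Gamma^y$ agree up to their last common layer, if there is one, and $\Gamma^0<\Gamma^y$ afterwards. Suppose that their last common layer is some $i\ge1$. Their kinks there differ, so they are at a Poisson point. We call this point the \emph{fork}, write $\fm$ for its weight, and put
\[
\Delta=\Gamma^y_{i+1}-\Gamma^0_{i+1}=\kappa_i(\Gamma^y)-\kappa_i(\Gamma^0).
\]
By (F2), $0<\Delta\le4\sqrt\fm$. If there is no fork, put $\Delta=\fm=0$. In case (b), a common starting point implies a common first step, so the two paths are disjoint when there is no fork.

\begin{lemma}\label{lem:fork}
Let $\varphi$ be a convex polynomial, let $c\in\RR$, and put $U=h(y)-h(0)+c$. For $0<i<L$, the quantity $J_i=-\EE[\varphi'(U)\kappa_i(\Gamma^y)]$ satisfies
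\[
\EE\Big[\frac{\varphi''(U)\,\Delta}{A(1+\fm)^A};\ \text{fork in layer }i\Big]\le J_i\le\EE\big[\varphi''(U)\,\Delta\,\fm;\ \text{fork in layer }i\big].
\]
\end{lemma}

\begin{proof}
For $u\in\{0,y\}$, let $f_u(x)$ be the best value of a path that passes through $(i,x)$ and ends at $(L,u)$, not counting its weight in layer $i$. Then $f_u\le h(u)$. The function $f_u$ is locally Lipschitz, tends to $-\infty$ at $\pm\infty$, and does not depend on layer $i$.

For a.e.\ $x$, the derivative $f_u'(x)$ is the kink at layer $i$ of the best such path. By (F3), the function
\[
g(x)=f_y(x)-f_0(x)=T((i,x),(L,y))-T((i,x),(L,0))
\]
is non-decreasing. For a.e.\ $x$, its derivative is the difference between the first steps of the two geodesics from $(i,x)$.

Adding the point $(i,x,m)$ to $\omega$ increases $h(u)$ by $e_u(x,m)=(m+f_u(x)-h(u))_+$. Kinks occur only at Poisson points, so Mecke's formula gives
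\[
J_i=-\EE\iint\varphi'(U+e_y-e_0)\,\partial_xe_y\;\rho(m)\,dx\,dm .
\]
Since $\int\partial_xe_y\,dx=0$, we may replace the first factor by $\psi=\varphi'(U+e_y-e_0)-\varphi'(U)$.

The functions $\psi$ and $e_y$ are locally Lipschitz. They vanish when $m=0$, and when $|x|$ is large compared with $m$. For smooth functions we have
\[
\partial_m(\psi\,\partial_xe_y)-\partial_x(\psi\,\partial_me_y)=\partial_m\psi\,\partial_xe_y-\partial_x\psi\,\partial_me_y .
\]
Multiply by $\bnu(m)$ and integrate, using $\bnu'=-\rho$. This gives
\begin{equation}\label{eq:jac}
\iint\psi\,\partial_xe_y\,\rho\,dx\,dm=\iint\big(\partial_m\psi\,\partial_xe_y-\partial_x\psi\,\partial_me_y\big)\,\bnu\,dx\,dm .
\end{equation}
Only first derivatives appear in \eqref{eq:jac}, so it extends to our functions by mollification. Large values of $m$ are harmless by \eqref{eq:ass}.

The Jacobian in \eqref{eq:jac} vanishes a.e.\ on $\{e_y=0\}$. It also vanishes a.e.\ on $\{e_0=0\}$, where $\psi$ is a function of $e_y$ alone. The remaining region is $m>m_0(x)$, where
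\[
m_0(x)=\max_{u\in\{0,y\}}\big(h(u)-f_u(x)\big)\ge0 .
\]
There $U+e_y-e_0=g(x)+c$, and the Jacobian equals $-\varphi''(g(x)+c)\,g'(x)$. Therefore
\begin{equation}\label{eq:J}
J_i=\EE\int\varphi''(g(x)+c)\,g'(x)\int_{m_0(x)}^\infty\bnu(m)\,dm\,dx .
\end{equation}

The added point lies on both geodesics when $m>m_0(x)$, and fails to do so when $m<m_0(x)$. In the first case it is the fork exactly when $g'(x)>0$, and then $\Delta=g'(x)$. So for any function $Y\ge0$, Mecke's formula gives
\begin{equation}\label{eq:palm}
\EE\big[\varphi''(U)\Delta Y(\fm);\ \text{fork in layer }i\big]=\EE\int\varphi''(g(x)+c)\,g'(x)\int_{m_0(x)}^\infty Y(m)\rho(m)\,dm\,dx .
\end{equation}
Finally, for $m_0\ge0$, assumption \eqref{eq:ass} gives
\[
\int_{m_0}^\infty\frac{\rho(m)\,dm}{A(1+m)^A}\le\int_{m_0}^\infty\bnu(m)\,dm\le\int_{m_0}^\infty m\rho(m)\,dm .
\]
Comparing \eqref{eq:J} with \eqref{eq:palm} proves the lemma.
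\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
By symmetry take $y>0$. Use boundary condition (a), and put
\[
U_y=Z_{L,y}=h(y)-h(0)+\frac{y^2}{2L}.
\]
Summation by parts gives
\[
\frac{dU_y}{dy}=-(\Gamma^y_L-\Gamma^y_{L-1})+\frac yL=-\sum_{0<i<L}\frac iL\,\kappa_i(\Gamma^y).
\]
Apply Lemma~\ref{lem:fork} with $\varphi(u)=u^{2q}$, and use $\Delta\le4\sqrt\fm$ and H\"older's inequality. For a.e.\ $y$,
\[
\frac d{dy}\EE U_y^{2q}=\sum_{0<i<L}\frac iL\,J_i\le C_q\,\EE\big[U_y^{2q-2}\fm^{3/2}\big]\le C_q\big(\EE U_y^{2q}\big)^{1-1/q}\big\|\fm^{3/2}\big\|_q .
\]
The fork lies on $\Gamma^0$. So by (F4), $\|\fm^{3/2}\|_q\le C_q(\log L)^{3A}$, uniformly in $y$. Integrating from $U_0=0$ gives $\|U_y\|_{2q}^2\le C_q\,y(\log L)^{3A}$.
\end{proof}

\subsection{The lower bound}\label{sec:low}
Lemma~\ref{lem:reg} is now available, and we use it with $n=L$. We do not yet know that nearby geodesics meet. We therefore choose $B$ close to a Brownian motion, so that the boundary plays the role of the fork when they do not.

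Let $\Lambda=L^2$, let $\alpha_k,\alpha_k'$ be i.i.d.\ standard Gaussian variables, and put
\[
B(x)=\sum_{k\ge1}c_k\big(\alpha_k\cos(kx/\Lambda)+\alpha_k'\sin(kx/\Lambda)\big),\qquad c_k=\Lambda^{1/2}k^{-1}e^{-k/(2\Lambda)}.
\]
The derivative of the covariance function of $B$ is $-\Xi$, where
\[
\Xi(d)=\sum_{k\ge1}\frac k\Lambda\,c_k^2\sin(kd/\Lambda)=\arctan\frac{\sin(d/\Lambda)}{e^{1/\Lambda}-\cos(d/\Lambda)} .
\]
Thus $|\Xi|\le\pi/2$, and $\Xi(d)\ge c\min(d,1)$ for $0\le d\le\Lambda$.

It follows that $B(x)-B(x')$ has variance at most $\pi|x-x'|$. Also, $B''$ and $B'''$ have bounded variances. So, uniformly in $x$ and $x'$,
\[
|B(x)-B(x')|\preceq1+|x-x'|^{1/2},\qquad|B''(x)|\preceq1.
\]
Use boundary condition (b). By these bounds, (F4) and (R1), a maximiser ending at a point $(i,x)$ in range starts at distance $\preceq i^{2/3}$ from $x$. By (R2), all its steps are $\preceq1$.

Put $U_y=h(y)-h(0)$ and $d_i=\Gamma^y_i-\Gamma^0_i\ge0$. We first show that the two paths rarely come very close without meeting. Fix $\varepsilon>0$, and put $K=L^\varepsilon$ and $\delta=K^{-A-3}$. Call a layer $0<i<L$ a \emph{near miss} if $0<d_i\le\delta$ and at least one of the two paths is at a Poisson point in that layer.

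\begin{lemma}\label{lem:miss}
The probability that there is a near miss tends to zero as $L\to\infty$, uniformly in $1\le y\le L$.
\end{lemma}

\begin{proof}
We treat near misses at which $\Gamma^y$ is at a Poisson point; the other case is symmetric. We keep the notation of the proof of Lemma~\ref{lem:fork}. Put $p=\Gamma^0_i$ and $\xi=\xi_i(p)$.

Call layer $i$ \emph{tame} if $\xi\le K$ and both $f_0$ and $f_y$ are $K$-Lipschitz on $[p-\delta,p+\delta]$. W.o.p.\ every near miss is tame. Indeed, $f_u'(x)$ is the difference of two steps. One belongs to a maximiser ending at $(i,x)$. The other belongs to a geodesic from $(i,x)$ to $(L,u)$, which has mean slope $\preceq1$ because $x$ is within $2\delta$ of $\Gamma^u_i$. Both steps are $\preceq1$.

We count tame near misses by Mecke's formula. Let $\mu_i$ be the $dx\,\nu(dm)$-measure of the set of points $(i,x,m)$ whose addition creates a tame near miss in layer $i$, with $\Gamma^y$ passing through the new point. Let $\mu_i'$ be the measure of the set of points in layer $i$ that become the fork when added. There is at most one fork, so $\sum_i\EE\mu_i'\le1$. It therefore suffices to show that $\mu_i\le CK^{-2}\mu_i'$.

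Suppose that $\mu_i>0$, and let $(i,x,m)$ be a point counted by $\mu_i$. It does not lie on $\Gamma^0$. So $\Gamma^0$, $p$ and $\xi$ are unchanged by its addition, and layer $i$ is tame in the original environment. In that environment,
\[
m+f_0(x)\le h(0)=\xi+f_0(p),\qquad m+f_y(x)\ge h(y)\ge\xi+f_y(p).
\]
Put $G=g(p+\delta)-g(p-\delta)$. For each $x\in[p-\delta,p+\delta]$, these inequalities confine $m$ to an interval of length at most $G$ inside $[\xi-\delta K,\xi+\delta K]$. By \eqref{eq:ass},
\[
\mu_i\le2\delta G\cdot A(2+K)^A\,\bnu(\xi-\delta K).
\]
The same inequalities give $h(y)\le\xi+f_y(p)+2\delta K$.

Now add instead a point $(i,x',m')$ with $|x'-p|\le\delta$, $g'(x')>0$ and $m'>\xi+3\delta K$. It lies on both geodesics, and so it becomes the fork. Since $g'\le2K$ on this interval, the allowed values of $x'$ have Lebesgue measure at least $G/(2K)$. Hence
\[
\mu_i'\ge\frac G{2K}\,\bnu(\xi+3\delta K).
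\]
The second bound in \eqref{eq:ass} controls the logarithmic derivative of $\bnu$. It gives $\bnu(\xi-\delta K)\le2\,\bnu(\xi+3\delta K)$ for large $L$. Thus $\mu_i\le C\delta K^{A+1}\mu_i'=CK^{-2}\mu_i'$.
\end{proof}

\begin{lemma}\label{lem:var}
Uniformly in $2\le y\le L$, we have $\EE U_y^2\ge yL^{-o(1)}$.
\end{lemma}

\begin{proof}
For a.e.\ $y$,
\[
h'(y)=B'(\Gamma^y_0)-\sum_{0<i<L}\kappa_i(\Gamma^y),\qquad
B'(\Gamma_0^y)=\sum_{k\ge1}\frac k\Lambda\big(\alpha_k'\partial_{\alpha_k}-\alpha_k\partial_{\alpha_k'}\big)h(y).
\]
For Lipschitz functions $\Psi,F$ of two independent standard Gaussian variables $\alpha,\alpha'$, integration by parts gives
\[
\EE\big[\Psi\,(\alpha'\partial_\alpha-\alpha\partial_{\alpha'})F\big]=\EE\big[\partial_{\alpha'}\Psi\,\partial_\alpha F-\partial_\alpha\Psi\,\partial_{\alpha'}F\big].
\]
Apply this to each pair $(\alpha_k,\alpha_k')$, with $\Psi=U_y$ and $F=h(y)$. The right side equals $c_k^2\,\EE\sin(kd_0/\Lambda)$. Summing over $k$ gives $\EE[U_yB'(\Gamma_0^y)]=\EE\,\Xi(d_0)$. By Lemma~\ref{lem:fork} with $\varphi(u)=u^2$,
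\begin{equation}\label{eq:deriv}
\frac d{dy}\EE U_y^2\ge2\,\EE\,\Xi(d_0)+2\,\EE\frac{\Delta}{A(1+\fm)^A}.
\end{equation}

Let $1\le y\le L$. Let $j$ be the layer of the fork, or $0$ if there is no fork. Let $i$ be the first layer in $(j,L)$ at which one of the two paths is at a Poisson point, or $i=L$ if there is no such layer. By (R4), w.o.p.\ $i-j\le K$.

Both paths are straight on $\II ji$. If there is a fork, then $d_i=(i-j)\Delta$. If there is none, their first steps differ by at most $d_0\sup|B''|$, so w.o.p.\ $d_i\le2K^2d_0$.

In the absence of near misses we have $d_i>\delta$; when $i=L$ this holds because $d_L=y\ge1$. By Lemma~\ref{lem:miss}, with probability at least $1/2$ we therefore have
\[
\Delta\ge\delta/K\qquad\text{or}\qquad d_0\ge\delta/(2K^2).
\]
W.o.p.\ also $\fm\le K$ and $d_0\le\Lambda$. So the right side of \eqref{eq:deriv} is at least $c\delta K^{-A-2}=cL^{-(2A+5)\varepsilon}$. Integrate over $[1,y]$, and recall that $\varepsilon$ is arbitrary.
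\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Fix a small $\varepsilon>0$, and put $y=L^{2/3-\varepsilon}$, $w=L^{2/3+\varepsilon/8}$ and $Z=Z_{L,y}$. W.o.p., both $\Gamma^0$ and $\Gamma^y$ start in $[-w,w]$. On this event, the monotonicity in (F3) gives
\[
T((0,-w),(L,y))-T((0,-w),(L,0))\le U_y\le T((0,w),(L,y))-T((0,w),(L,0)).
\]
By (F1), each of the two bounds has the law of $Z$ plus a constant of size $O(wy/L)=O(\sqrt y\,L^{-3\varepsilon/8})$. Hence
\[
\EE U_y^2\le C\,\EE Z^2+CyL^{-3\varepsilon/4}+o(1),
\]
and Lemma~\ref{lem:var} gives $\EE Z^2\ge yL^{-o(1)}$. By H\"older's inequality and Proposition~\ref{prop:upper},
\[
\EE Z_+=\tfrac12\,\EE|Z|\ge\frac{(\EE Z^2)^{3/2}}{2(\EE Z^4)^{1/2}}\ge\sqrt y\,L^{-o(1)} .
\]

A path from $(0,0)$ to $(2L,0)$ may pass through either $(L,0)$ or $(L,y)$. Let $Z'$ be an independent copy of $Z$. By \eqref{eq:concat} and Jensen's inequality,
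\[
a(2L)-2a(L)\ge\EE\big(Z+Z'-y^2/L\big)_+\ge\EE Z_+-y^2/L .
\]
Since $y^2/L=\sqrt y\,L^{-3\varepsilon/2}$, the right side is at least $L^{1/3-\varepsilon/2-o(1)}$. As $\varepsilon$ is arbitrary, the proposition follows.
\end{proof}

\end{document}
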